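\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bG}{\mathbb G}
\newcommand{\Fb}{\overline{\F}_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\m}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\rb}{\bar r}
\newcommand{\s}{\sigma}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Frob}{Frob}
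\DeclareMathOperator{\ad}{ad}

\title[Tensor product decompositions of automorphic representations]{Tensor product decompositions of mod $p$ and $p$-adic automorphic representations of definite quaternion algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hecke eigenspace attached to a generic mod $p$ Galois representation $\rb$ in the automorphic forms on a totally definite quaternion algebra over a totally real field $F$. We show that it is a restricted tensor product of local factors over all finite places of $F$, as conjectured by Buzzard, Diamond and Jarvis. If $\rb$ is indecomposable at the places $v$ above $p$, then completed homology is a tensor product as well, and every Hecke eigenspace in completed cohomology is a multiple of a completed tensor product of Banach space representations of the groups $GL_2(F_v)$. The proof is by Clifford theory and needs no $p$-adic local Langlands correspondence.
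\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\addtocounter{subsection}{1}

This paper proves the local-global compatibility conjecture of Buzzard, Diamond and Jarvis \cite[Conj. 4.7]{BDJ} for generic Galois representations (Theorem \ref{main}). From it we obtain a tensor product decomposition of the Banach space representations in completed cohomology (Theorem \ref{banach}). Throughout, $F$ is a totally real field in which $p$ is unramified, $P$ is the set of places above $p$, and $D$ is a totally definite quaternion algebra over $F$ which splits at $P$. We put $\bG=(D\otimes_F\mathbb A_F^\infty)^\times$ and $G_w=(D\otimes_FF_w)^\times$.

Let $\rb:\cG_F\to GL_2(\Fb)$ be a continuous irreducible representation, and let $\rb_w$ be its restriction to $\cG_{F_w}$. Denote by $\pi_{\rb}$ the space of smooth functions $D^\times\backslash\bG\to\Fb$ on which, for all but finitely many $w$, the Hecke operators $T_w$ and $q_wS_w$ act by the trace and the determinant of $\rb(\Frob_w)$. Over the complex numbers such an eigenspace is an irreducible representation of $\bG$, so it is a tensor product by Flath's theorem. The representation $\pi_{\rb}$ is reducible. The conjecture says that it is a tensor product all the same. It also prescribes the factors away from $p$, and the Serre weights of the factors above $p$.

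We assume that $\rb$ is \emph{modular}: some non-zero vector of $\pi_{\rb}$ is fixed by $GL_2(\cO_{F_w})$ for all $w\notin P$ at which neither $D$ nor $\rb$ ramifies.\footnote{For generic $\rb$ this is equivalent to $\pi_{\rb}\neq0$, cf. \cite[\S3.2]{BD}.} We call $\rb$ \emph{generic} if it satisfies the hypotheses of \cite[\S1.1]{BHHMS3} at every place above $p$:
\begin{enumerate}
\item[(G1)] The restriction of $\rb$ to $\cG_{F(\zeta_p)}$ is irreducible.
\item[(G2)] If $w\notin P$ and $D$ or $\rb$ ramifies at $w$, then $\Hom(\rb_w,\rb_w(1))=0$.
\item[(G3)] Let $v\in P$, $f_v=[F_v:\Q_p]$ and $n=\max\{12,2f_v+1\}$. Up to twist, inertia acts on $\rb_v^{\rm ss}$ by $\omega_{f_v}^h\oplus1$ or by $\omega_{2f_v}^h\oplus\omega_{2f_v}^{q_vh}$. Here $\omega_{f_v},\omega_{2f_v}$ are fundamental characters and $h=\sum_{j=0}^{f_v-1}(r_j+1)p^j$ with $n\le r_j\le p-3-n$, except that $n+1\le r_0\le p-2-n$ in the second case.
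\end{enumerate}

\begin{theorem}[Theorem \ref{main}]\label{mainintro}
If $\rb$ is modular and generic, then
\[
\pi_{\rb}\cong{\bigotimes_w}'\,\pi_w
\]
for admissible smooth representations $\pi_w$ of $G_w$ with the following properties.
\begin{enumerate}
\item[(i)] For $v\in P$, the $GL_2(\cO_{F_v})$-socle of $\pi_v$ is the direct sum of the Serre weights of $\rb_v$, each taken once.
\item[(ii)] If $w\notin P$ and $D$ splits at $w$, then $\pi_w$ is attached to $\rb_w$ by the modified mod $p$ local Langlands correspondence of \cite[\S5]{EH}.
\item[(iii)] If $D$ ramifies at $w$, then $\pi_w$ is irreducible, and it is the reduction of the representation attached to a lift of $\rb_w$ by the local Langlands and Jacquet--Langlands correspondences. \qed
\end{enumerate}
\end{theorem}

\begin{remark}
For modular curves, a decomposition of this kind is due to Emerton \cite{Eme}, who uses the $p$-adic Langlands correspondence for $GL_2(\Q_p)$. Over a general $F$, a place with $F_v=\Q_p$ can be separated from the others by Pa\v sk\=unas' theory \cite{Pas}, cf. \cite{GN,Pan,PT}. There is no such theory for $F_v\ne\Q_p$. Lacking a decomposition, Breuil and Diamond \cite{BD} defined a substitute for $\pi_v$ by fixing auxiliary data at all other places. The structure of this representation of the single group $G_v$ has been investigated in \cite{EGS,BHHMS1,HW,Wang,BHHMS2,BHHMS3}, and those results are an essential input here (Theorem \ref{known}). Bertoletti \cite{Ber1,Ber2} proves finite length without a multiplicity one assumption on the tame level. As far as we know, the conjecture had not been proved for any $\rb$ when two places above $p$ have $F_v\neq\Q_p$.
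\end{remark}

\begin{remark}
We do not treat non-generic $\rb$, or the companion conjecture for Shimura curves. Nor do we show that $\pi_v$ depends only on $\rb_v$ for $v\in P$. That is a separate question, cf. \cite{Local}.
\end{remark}

The proof of Theorem \ref{mainintro} starts from the method by which Ban and Strauch \cite[\S\S2, 3.2]{BS} restrict Banach space representations from $GL_2(\Q_p)$ to $SL_2(\Q_p)$. For a normal subgroup, the sum of the irreducible subrepresentations is stable under the whole group, Schur's lemma computes the multiplicities, and reduction mod $p$ controls the components. We apply this to the normal subgroup $G_v$ of $\prod_{u\in P}G_u$. Its index is infinite and our representation is reducible, so the sum in question need not be the whole space. We first show that the restriction to $G_v$ is built by extensions from finitely many representations satisfying Schur's lemma. A count of Serre weights then shows that all these extensions split. This is done axiomatically in Section \ref{sec:clifford}. In Section \ref{sec:global} we verify the axioms and add the places away from $p$. For the latter we use the numerical criterion of Wiles and Diamond and, as in \cite{Eme}, the local Langlands correspondence in families.

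The last section returns to Banach spaces. Let $R_\Sigma$ be the ring of deformations of $\rb$ which have fixed determinant and are unramified outside $\Sigma\cup P$. Let $M_\Sigma^U$ be completed homology of tame level $U$, localized at $\rb$ (see \ref{sec:setup} and \ref{sec:tame}).

\begin{theorem}[Theorem \ref{banach}]
Suppose that $\rb$ is modular and generic, and that $\rb_v$ is indecomposable for all $v\in P$. Then
\[
M_\Sigma^U\cong\cN^U\otimes_{R_\Sigma}\widehat{\bigotimes_{v\in P}}L_v ,
\]
where $\cN^U$ is a finitely generated $R_\Sigma$-module and $L_v$ is a flat deformation of $\pi_v^\vee$ over $R_\Sigma$. In particular, the eigenspace in completed cohomology of any characteristic zero point $x$ of $R_\Sigma$ is a finite sum of copies of $\widehat\bigotimes_{v\in P}\Pi_v(x)$, where $\Pi_v(x)$ is an admissible unitary Banach space representation of $GL_2(F_v)$ with reduction $\pi_v$. \qed
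\end{theorem}

\subsection{Notation}

Let $E/\Q_p$ be a finite extension with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge $E$ whenever convenient. The absolute Galois group of a field $k$ is $\cG_k$, the cyclotomic character is $\varepsilon$, and its reduction is $\omega$. For a finite place $w$ we write $\varpi_w$ for a uniformizer, $q_w$ for the order of the residue field, and $\Frob_w$ for an arithmetic Frobenius. Local correspondences, types and Serre weights are normalized to be compatible with the global correspondence. Our references differ from this by duals and twists, which do not affect (G1)--(G3).

We write $X^\vee=\Hom_\F(X,\F)$ and $X^d=\Hom_\cO(X,\cO)$, and $X[I]$ for the elements killed by $I$. If $K$ acts on $X$ and $V$ is a representation of $K$, then $X(V)=\Hom_K(V,X)$. For a compact group $U$, averaging over $U$ is denoted by $e_U$. A compact module $M$ over a complete noetherian local ring $R$ with residue field $\F$ is flat if and only if it is topologically free, if and only if $\Tor_1^R(\F,M)=0$.

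\section{Restrictions of representations of products of \texorpdfstring{$p$}{p}-adic Lie groups}\label{sec:clifford}

\subsection{Iterated extensions}\label{sec:iter}

Let $G$ be a $p$-adic Lie group. Let $\tau_1,\dots,\tau_m$ be finitely generated smooth $\F$-representations of $G$ with $\dim\Hom_G(\tau_i,\tau_j)=\delta_{ij}$. Denote by $\cC$ the category of smooth representations having a finite filtration with graded pieces among the $\tau_i$.

By Ringel's simplification theorem \cite[1.2]{Rin}, $\cC$ is closed under kernels, images, cokernels and extensions. It is an abelian category of finite length, and its simple objects are the $\tau_i$. We write $[X:\tau_i]$ for multiplicities in $\cC$. If $X$ is a directed union of objects of $\cC$, it follows that the evaluation map
\[
\bigoplus_i\tau_i\otimes\Hom_G(\tau_i,X)\longrightarrow X
\]
is injective. We denote its image by $X_0$.

Let $\s$ be a representation of a compact open subgroup such that, for some $i$, we have $\dim\tau_j(\s)=\delta_{ij}$ for all $j$. By left exactness, $\dim X(\s)\le[X:\tau_i]$ for all $X\in\cC$. We call $X$ \emph{$\s$-full} if equality holds.

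\begin{lemma}\label{full}
Let $0\to X'\to X\to X''\to0$ be exact in $\cC$, and let $X$ be $\s$-full. Then $X'$ and $X''$ are $\s$-full, and $X(\s)\to X''(\s)$ is surjective.
\end{lemma}

\begin{proof}
The two ends of $\dim X(\s)\le\dim X'(\s)+\dim X''(\s)\le[X':\tau_i]+[X'':\tau_i]$ are equal.
\end{proof}

\subsection{Restrictions of eigenspaces}\label{sec:axioms}

In this subsection $P$ is any non-empty finite set. For $v\in P$, let $G_v$ be a $p$-adic Lie group, $K_v$ a compact open subgroup, and $K_v^1$ an open normal pro-$p$ subgroup of $K_v$. We assume that all irreducible $\F$-representations of $K_v/K_v^1$ are absolutely irreducible. Let $W_v$ be a non-empty set of such representations with $|W_v|\le|\F|$. Call $\s,\s'\in W_v$ \emph{adjacent} if each has a non-split extension by the other over $K_v/K_v^1$. We assume that this makes $W_v$ a connected graph.

Put $G=\prod_vG_v$ and $K=\prod_vK_v$. For $T\subset P$, let $W_T$ be the set of representations $\bigotimes_{v\in T}\s_v$ with $\s_v\in W_v$, and put $W=W_P$.

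Let $(R,\m)$ be a complete noetherian local $\F$-algebra with residue field $\F$. Let $H$ be an admissible smooth representation of $G$ with a commuting action of $R$, such that every vector is killed by a power of $\m$. Put $\pi=H[\m]$. Suppose that a finite sequence $a(\s)$ in $\m$ is given for every $v$ and every $\s\in W_v$. For $\s=\bigotimes\s_v\in W_T$, let $a(\s)$ be the concatenation of the $a(\s_v)$, and put $R(\s)=R/(a(\s))$. We make three assumptions.
\begin{enumerate}
\item[(C1)] $H$ is injective as a smooth representation of $K$, and every irreducible $K$-subrepresentation of $H$ lies in $W$.
\item[(C2)] For $\s\in W_v$, the sequence $a(\s)$ kills $H(\s)$. For $\s\in W$, the sequence $a(\s)$ is $R$-regular and $H(\s)^\vee\cong R(\s)$.
\item[(C3)] For $v\in P$ and $\s\in W_{P\setminus\{v\}}$, the module $H(\s)^\vee$ is flat over $R(\s)$. The $G_v$-representation $\pi(\s)$ is generated by $\pi(\s)^{K_v^1}$, and each element of $W_v$ is a Jordan--H\"older factor of $\pi(\s)^{K_v^1}$ exactly once.
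\end{enumerate}
For $T\subsetneq P$ and $\s\in W_T$, the pair $(H(\s),R(\s))$ satisfies the same assumptions for the set $P\setminus T$. In the situation of (C3), the $K_v$-socle of $\pi(\s)$ is $\bigoplus_{s\in W_v}s$, by (C1) and (C2).

\begin{lemma}\label{indep}
The isomorphism class of the $G_v$-representation $\pi(\s)$ does not depend on $\s\in W_{P\setminus\{v\}}$.
\end{lemma}

\begin{proof}
We may assume that $P=\{v,u\}$, and it is enough to compare adjacent $\s,\s'\in W_u$. Choose a non-split extension $0\to\s'\to V\to\s\to0$ over $K_u/K_u^1$. By (C1), the sequence $0\to H(\s)\to H(V)\to H(\s')\to0$ is exact. For $c$ in the ideal $(a(\s))$ and $y\in\pi(\s')$, choose a lift $\tilde y\in H(V)$ and put $\varphi_c(y)=c\tilde y$. Since $c$ kills $H(\s)$ and $\m\tilde y\subset H(\s)$, this defines a $G_v$-map $\varphi_c:\pi(\s')\to\pi(\s)$. It depends linearly on $c$.

Let $s\in W_v$. The cosocle of $V$ is $\s$, which occurs once in $\pi(s)^{K_u^1}$. Hence $\dim\pi(s\otimes V)\le1$, and $H(s\otimes V)^\vee$ is a cyclic $R$-module. By (C2), the part of $H(s\otimes V)$ killed by $a(s\otimes\s)$ is therefore exactly $H(s\otimes\s)$. Lift a non-zero element of $\pi(s\otimes\s')$ to $H(s\otimes V)$. The lift is killed by $a(s)$, so it is not killed by $a(\s)$. Thus those $c$ for which $\varphi_c$ kills the copy of $s$ in the socle of $\pi(\s')$ form a proper subspace of $(a(\s))$.

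An $\F$-vector space is not a union of $|\F|$ proper subspaces. So some $\varphi_c$ is injective on the socle, and hence injective. By symmetry $\pi(\s)$ also embeds into $\pi(\s')$. Both representations are admissible, so they are isomorphic.
\end{proof}

We denote this representation of $G_v$ by $\pi_v$.

\begin{theorem}\label{factor}
Assume {\rm(C1)--(C3)}. Then $H^\vee$ is flat over $R$, and $\pi\cong\bigotimes_{v\in P}\pi_v$.
\end{theorem}

\begin{proof}
We use induction on $|P|$, the case $|P|=1$ being part of (C3). Fix $u\in P$. Write $G'$, $K'$, $K'^1$ and $W'$ for the products over $P\setminus\{u\}$.

An endomorphism of $\pi_u$ which kills the $K_u$-socle maps $\pi_u^{K_u^1}$ onto a subrepresentation with no Jordan--H\"older factor in $W_u$. That subrepresentation is zero, so the endomorphism is zero by (C3). Hence $\End_{G_u}(\pi_u)$ is a subalgebra of $\F^{W_u}$, and so it is isomorphic to some $\F^m$. We obtain $\pi_u=\tau_1\oplus\dots\oplus\tau_m$ with $\dim\Hom(\tau_i,\tau_j)=\delta_{ij}$. Each $\s\in W_u$ lies in the socle of exactly one $\tau_i$. We apply \ref{sec:iter} to these representations of $G_u$.

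\medskip
\emph{Step 1. Let $\s\in W_u$, let $a=a(\s)$, and let $U\subset K'$ be an open subgroup. Then $H[a]^U$ and $\pi^U$ are $\s$-full objects of $\cC$.}

Let $\s'\in W'$. By (C2) and (C3), $a$ is regular on $H(\s')^\vee$, and the quotient by $a$ is flat over the artinian ring $R(\s\otimes\s')$. Let $\ell$ be the length of this ring. Then $H(\s')[a]$ has a filtration with $\ell$ graded pieces, all isomorphic to $\pi(\s')\cong\pi_u$. Moreover $(H(\s')[a])(\s)=H(\s\otimes\s')$ has dimension $\ell$. So $H(\s')[a]$ is a $\s$-full object of $\cC$. For irreducible $\s'\notin W'$ we have $H(\s')=0$.

Now let $V$ be a finite-dimensional smooth representation of $K'$. The functor $V\mapsto H(V)$ is exact. By d\'evissage, $a$ is regular on $H(V)^\vee$, the functor $V\mapsto H(V)[a]$ is exact, and $H(V)[a]\in\cC$. The dimension of $(H(V)[a])(\s)=H(\s\otimes V)$ is additive in $V$, so $H(V)[a]$ is $\s$-full. Taking $V=\F[K'/U]$ gives the claim for $H[a]^U$. Finally, $\pi^U$ is the kernel of the map $H[a]^U\to(H[a]^U)^n$ given by generators of $\m$, and Lemma \ref{full} applies.

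\medskip
\emph{Step 2. $H^\vee$ is flat.}

Fix $j>0$. Put $Z_U=\Ext^j_R(\F,H^U)$ and $Z=\varinjlim Z_U=\Ext^j_R(\F,H)$. We must show that $Z=0$. With $\s$ and $a$ as above, regularity gives $Z_U=\Ext^j_{R(\s)}(\F,H[a]^U)$. This is the cohomology of a complex whose terms are finite sums of copies of $H[a]^U$. So $Z_U\in\cC$, and Lemma \ref{full} gives $Z_U(\s)=\Ext^j_{R(\s)}(\F,H(\s)^U)$. By induction,
\[
Z(\s)=\Ext^j_{R(\s)}(\F,H(\s))=0\qquad\text{for all }\s\in W_u.
\]
The kernels of the transition maps out of $Z_U$ lie in $\cC$, so they stabilize. Therefore the image of $Z_U$ in $Z$ lies in $\cC$. If it were non-zero, it would contain some $\tau_i$, and hence some $\s\in W_u$. Thus $Z=0$.

\medskip
\emph{Step 3. For $X=\pi^{K'^1}$ we have $X_0=X$.}

Write $X_0=\bigoplus_j\tau_j\otimes Y_j$, where the $Y_j$ are finite-dimensional representations of $K'$. If $X_0\ne X$, then $Y=\Hom_{G_u}(\tau_i,X/X_0)$ is non-zero for some $i$. The connecting map is a $K'$-equivariant injection
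\[
Y\hookrightarrow\Ext^1_{G_u}(\tau_i,X_0)=\bigoplus_j\Ext^1_{G_u}(\tau_i,\tau_j)\otimes Y_j .
\]
So an irreducible subrepresentation $\s'$ of $Y$ embeds into some $Y_j$, and $\s'\in W'$ by (C1). Choose $\s\in W_u$ in the socle of $\tau_i$. By Step 1 and Lemma \ref{full},
\[
\s'\subset Y\subset(X/X_0)(\s)=X(\s)/X_0(\s).
\]
On the other hand $X_0$ contains $\pi(\s')\otimes\s'\cong\pi_u\otimes\s'$, so $X_0(\s)$ contains $\s'$. Hence $\s'$ occurs at least twice in $X(\s)$. But $X(\s)\cong\bigotimes_{v\ne u}\pi_v^{K_v^1}$ by induction, and this contradicts (C3).

\medskip
\emph{Step 4. Conclusion.}

The subspace $\pi_0=\bigoplus_i\tau_i\otimes\Hom_{G_u}(\tau_i,\pi)$ of $\pi$ is stable under $G$. Let $\s\in W_u$. By induction $\pi(\s)\cong\bigotimes_{v\ne u}\pi_v$, which is generated by its $K'^1$-invariants. By Step 3 these lie in the $G'$-subrepresentation $\pi_0(\s)$. Hence $\pi_0(\s)=\pi(\s)$. Step 1 and Lemma \ref{full} now give $(\pi^U/\pi_0^U)(\s)=0$ for all $U$ and all $\s\in W_u$. As $\pi^U/\pi_0^U$ lies in $\cC$, it is zero. So $\pi=\pi_0$.

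Taking $\s$ in the socle of $\tau_i$, we find $\Hom_{G_u}(\tau_i,\pi)\cong\pi(\s)\cong\bigotimes_{v\ne u}\pi_v$ for every $i$. The theorem follows.
\end{proof}

\subsection{Restrictions of deformations}

Let $(R,\m)$ be a complete noetherian local $\cO$-algebra with residue field $\F$, and put $R_n=R/\m^n$. A \emph{deformation} over $R$ of a smooth $\F$-representation $\tau$ is a system $(X_n)$ of smooth representations on free $R_n$-modules, with identifications $X_{n+1}\otimes R_n=X_n$ and $X_1=\tau$. The use of the algebra $\cE$ below is modelled on \cite{Pas}.

\begin{proposition}\label{deform}
Let $\tau'$ and $\tau''$ be finitely generated admissible $\F$-representations of $p$-adic Lie groups $G'$ and $G''$, both with endomorphism ring $\F$. Every deformation of $\tau'\otimes\tau''$ is the tensor product over $R$ of a deformation of $\tau'$ and a deformation of $\tau''$.
\end{proposition}

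\begin{proof}
Let $\cC$ be the category of smooth $\cO[G']$-modules which are finite iterated extensions of $\tau'$. As in \ref{sec:iter}, it is abelian of finite length, with one simple object. By \cite[Ch. IV]{Gab} there is an $\cO$-linear equivalence $\Phi$ from $\cC$ to the finite discrete modules over a local pseudocompact $\cO$-algebra $\cE$ with residue field $\F$. The objects of $\cC$ are finitely generated. So $\Phi$ extends to an exact equivalence between directed unions of objects of $\cC$ and discrete $\cE$-modules.

Let $(X_n)$ be a deformation of $\tau'\otimes\tau''$, and let $U\subset G''$ be compact open. The groups $H^j(U,\tau'')$ are finite-dimensional, so $H^j(U,X_1)\in\cC$ for all $j$. By d\'evissage $H^j(U,X_n)\in\cC$. In particular, $X_n=\bigcup_UX_n^U$ is a directed union of objects of $\cC$. Put $X_n''=\Phi(X_n)$, a smooth $R_n[G'']$-module. Being exact, $\Phi$ commutes with tensoring by finite $R_n$-modules. Hence $(X_n'')$ is a deformation of $\Phi(X_1)=\tau''$.

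Since $\End(\tau'')=\F$, induction on $n$ gives $\End_{R_n[G'']}(X_n'')=R_n$. So $\cE$ acts on the $X_n''$ through compatible continuous homomorphisms $\cE\to R_n$. Put $X_n'=\Phi^{-1}(R_n)$. Then $(X_n')$ is a deformation of $\tau'$. We have $\Phi(X_n'\otimes_{R_n}X_n'')=X_n''=\Phi(X_n)$, compatibly with $n$ and with the actions of $\cE$, $R$ and $G''$. Therefore $X_n\cong X_n'\otimes_{R_n}X_n''$.
\end{proof}

\section{Automorphic forms on \texorpdfstring{$D^\times$}{D*}}\label{sec:global}

For the rest of the paper $\rb$ is modular and generic, and $P$ is the set of places above $p$. We put $K_w=GL_2(\cO_{F_w})$ when $D$ splits at $w$.

\subsection{Types and deformation rings}\label{sec:setup}

Let $S$ consist of the places $w\notin P$ at which $D$ or $\rb$ ramifies, together with an auxiliary place as in \cite[\S8.1]{BHHMS1}. The vanishing in (G2) holds at the auxiliary place too. The letter $\Sigma$ denotes a finite set of finite places with $S\subset\Sigma$ and $\Sigma\cap P=\emptyset$, and $G_\Sigma=\prod_{w\in\Sigma}G_w$. A \emph{level} is a compact open subgroup $U=\prod U_w$ of $G_\Sigma$ of pro-order prime to $p$.

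Let $\psi$ be the Teichm\"uller lift of $\omega^{-1}\det\rb$. Let $(R_\Sigma,\m)$ be the universal ring for deformations of $\rb$ which are unramified outside $\Sigma\cup P$ and have determinant $\psi\varepsilon$. Consider the smooth functions $D^\times\backslash\bG\to\cO$ which have central character $\psi$ and are fixed by $K_w$ for $w\notin\Sigma\cup P$. Let $\cA_\Sigma$ be the localization of this module at $\rb$, and put $H_\Sigma=\cA_\Sigma/\varpi$. Then
\begin{equation}\label{classical}
\cA_\Sigma\otimes\overline\Q_p=\bigoplus_f\ \bigotimes_{w\in\Sigma\cup P}\pi_{f,w},
\end{equation}
where $f$ runs over distinct weight two eigensystems whose Galois representations $\rho_f$ lift $\rb$. The representation $\pi_{f,w}$ corresponds to $\rho_f|_{\cG_{F_w}}$, and it is infinite-dimensional if $D$ splits at $w$.

As $p\ge5$ is unramified in $F$, the finite stabilizers which occur at any finite level have order prime to $p$. So $H_\Sigma$ is the corresponding space of $\F$-valued forms. The ring $R_\Sigma$ acts on $\cA_\Sigma$, and it is topologically generated by traces of Frobenius elements outside any finite set. Hence $H_\Sigma[\m]\otimes\Fb$ is the space of vectors in $\pi_{\rb}$ fixed by all $K_w$ with $w\notin\Sigma\cup P$.

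For $v\in P$, let $K_v^1$ be the first congruence subgroup of $K_v$ and $Z_v^1$ its center. The statement about stabilizers also shows that $H_\Sigma^U$ is an injective representation of $\prod_PK_v/Z_v^1$, and that the $\prod_PK_v^1$-invariants of $\cA_\Sigma^U$ are projective over $\cO[\prod_PK_v/K_v^1]$.

Let $W_v$ be the set of Serre weights of $\rb_v$. Under adjacency it is the set of vertices of a hypercube, so it is connected, cf. \cite[\S2.4]{BHHMS1} and \cite[\S4]{Wang}. For $\s\in W_v$, choose a non-scalar tame type whose reduction has $\s$ as its only Jordan--H\"older factor in $W_v$ \cite[\S3.5]{EGS}, and a lattice $\Lambda_\s$ in it. By (G3), the ring of liftings of $\rb_v$ with determinant $\psi\varepsilon$ is formally smooth of relative dimension $3+3f_v$. Its potentially Barsotti--Tate quotient of the chosen type is formally smooth of relative dimension $3+f_v$ \cite[Thm. 7.2.1]{EGS}. So this quotient is defined by $2f_v$ equations. After choosing a basis of the universal deformation, we obtain from them a sequence $a(\s)$ in $R_\Sigma$.

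For $T\subset P$ and $\s\in W_T$, define $a(\s)$ and $R_\Sigma(\s)$ as in \ref{sec:axioms}, and put
\[
\cA_\Sigma(\s)=\Hom_{\prod_TK_v}\Big(\bigotimes_{v\in T}\Lambda_{\s_v},\cA_\Sigma\Big).
\]
Classical local-global compatibility shows that $a(\s)$ kills $\cA_\Sigma(\s)$. We drop $\s$ from the notation when $T$ is empty.

To state what is known at one place, fix $v\in P$. Let $D_0(\rb_v)$ be the representation of $K_v/K_v^1$ defined in \cite[\S13]{BP}. It has socle $\bigoplus_{\s\in W_v}\s$ and contains each $\s\in W_v$ once. Let $I\supset I_1$ be the Iwahori and pro-$p$ Iwahori subgroups, and let $\mathfrak n$ be the maximal ideal of $\Lambda=\F[[I_1/Z_v^1]]$. We say that an admissible representation $\tau$ of $G_v$ with central character $\bar\psi$ is \emph{of type $r$} if it satisfies the four conditions of \cite[\S2.1]{BHHMS3}:
\begin{enumerate}
\item $\tau^{K_v^1}\cong D_0(\rb_v)^{\oplus r}$;
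\item each character of $I$ in $\tau^{I_1}$ has the same multiplicity in $\tau[\mathfrak n^3]$ as in $\tau^{I_1}$;
\item $\Ext^{2f_v}_\Lambda(\tau^\vee,\Lambda)\cong\tau^\vee\otimes(\bar\psi\circ\det)$, equivariantly for $G_v$;
\item $\Ext^j_{I/Z_v^1}(\chi,\tau)$ has dimension $r\binom{2f_v}{j}$ if the character $\chi$ occurs in $\tau^{I_1}$, and is zero otherwise.
\end{enumerate}

\begin{theorem}\label{known}
Let $U\subset G_S$ be a sufficiently small level.
\begin{enumerate}
\item[(i)] For every $\Sigma$, all irreducible $\prod_PK_v$-subrepresentations of $H_\Sigma$ lie in $W$.
\item[(ii)] For $\s\in W$, the $R_S(\s)$-module $(\cA_S(\s)^U)^d$ is free and non-zero.
\item[(iii)] For $\s\in W_{P\setminus\{v\}}$, the $R_S(\s)$-module $(\cA_S(\s)^U)^d$ is flat, and $H_S(\s)^U[\m]$ is of type $r$ for some $r\ge1$.
\item[(iv)] A representation of type $1$ is generated by its $K_v^1$-invariants. It is indecomposable if $\rb_v$ is indecomposable, and absolutely irreducible if $\rb_v$ is irreducible.
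\end{enumerate}
\end{theorem}

Part (i) belongs to the weight part of Serre's conjecture, cf. \cite[\S9]{EGS}. Part (ii) is the Taylor--Wiles theorem in Diamond's form, all local conditions being formally smooth, cf. \cite{Dia} and \cite[\S8.2]{BHHMS1}. The flatness in (iii) is deduced in \cite[\S\S8.4, 8.5]{BHHMS1}, by means of \cite[A.30]{GN}, from the value of the Gelfand--Kirillov dimension. That value is given by \cite[Thm. 1.1]{BHHMS1} for semisimple $\rb_v$ and by \cite[Thm. 6.3]{Wang} in general. For the rest of (iii) see \cite[\S\S1.2, 2.6]{BHHMS3}. Part (iv) is proved in \cite[\S3.3]{BHHMS2} for semisimple $\rb_v$, and in \cite[\S4.4]{BHHMS3} otherwise; see also \cite{HW}.

By (i) and the projectivity above, $\cA_\Sigma(\s)/\varpi\cong H_\Sigma(\s)$ for all $T$ and all $\s\in W_T$.

\subsection{Places not above \texorpdfstring{$p$}{p}}\label{sec:tame}

To each $w\in\Sigma$ we attach a ring $R_w$ with a map to $R_\Sigma$, a projector $e_w$, and an admissible smooth right $R_w[G_w]$-module $\cV_w$, such that:
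\begin{enumerate}
\item[(V1)] $\cV_we_w$ is free of rank one over $R_w$ and generates $\cV_w$;
\item[(V2)] $\cV'e_w\neq0$ for every non-zero submodule $\cV'\subset\cV_w$;
\item[(V3)] for every $f$, the smooth dual of $\pi_{f,w}$ is a quotient of the specialization of $\cV_w$ at $\rho_f$.
\end{enumerate}

Suppose first that $D$ splits at $w$. Let $R_w$ be the ring of liftings of $\rb_w$ with determinant $\psi\varepsilon$. It is reduced and flat over $\cO$, cf. \cite[\S2]{Sho}. A basis of the universal deformation, which may depend on $w$, gives a map $R_w\to R_\Sigma$. Fix a non-trivial character $\theta:\varpi_w^{-1}\cO_{F_w}/\cO_{F_w}\to\cO^\times$. Evaluated on $b$, it is a character of the compact group
\[
J_w=\left\{\begin{pmatrix}a&b\\0&1\end{pmatrix}: a\in1+\varpi_w\cO_{F_w},\ b\in\varpi_w^{-1}\cO_{F_w}\right\},
\]
whose pro-order is prime to $p$. Let $e_w$ be the projector onto the $\theta$-eigenspace.

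After extension of scalars, $X\mapsto e_wX$ is the Whittaker functor. Indeed, regard $X$ as a sheaf on the character group of the upper unipotent subgroup. The $\theta$-eigenspace of $\varpi_w^{-1}\cO_{F_w}$ is the space of sections over a set on which $1+\varpi_w\cO_{F_w}$ acts simply transitively, so $e_wX$ is a stalk.

Let $\cV_w$ be the module attached to the universal lifting by the local Langlands correspondence in families \cite[\S6.2]{EH}. It exists by \cite{Hel2,HM}, and it satisfies (V1) and (V3). It satisfies (V2) because it is torsion-free and its fibers at the generic points of $R_w$ are irreducible and have Whittaker models.

At the remaining places we use the following lemma.

\begin{lemma}\label{ramified}
If $D$ ramifies at $w$, then $\pi_{f,w}$ does not depend on $f$, and its reduction is absolutely irreducible.
\end{lemma}

\begin{proof}
If $\rb_w$ is irreducible, then $H^0$ and $H^2$ of $\ad^0\rb_w$ vanish, and hence so does $H^1$. So $\rb_w$ has only one lift with determinant $\psi\varepsilon$. The reduction of $\pi_{f,w}$ is irreducible by \cite{Vig1}.

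Let $\rb_w$ be reducible. The restriction of $\rho_f$ to $\cG_{F_w}$ is irreducible or special. In the first case it is a twist of a tame representation induced from the unramified quadratic extension, and $p$ divides $q_w+1$. So in both cases $\rb_w^{\rm ss}=\bar\chi\oplus\bar\chi\omega$. Now (G2) forces $\omega^2\ne1$ on $\cG_{F_w}$. This excludes the first case and determines $\bar\chi$. Thus $\pi_{f,w}$ is a character whose square and whose reduction are independent of $f$. Since $p$ is odd, these determine it.
\end{proof}

For such $w$, let $\vartheta_w$ be a lattice in $\pi_{f,w}$, and put $R_w=\cO$ and $\cV_w=\vartheta_w^d$. The algebra $\cO[G_w]$ acts on $\cA_\Sigma$ through its quotient $\End_\cO(\vartheta_w)$. Let $e_w$ be a rank one projector in this matrix algebra. Then (V1)--(V3) hold.

In both cases we define $\pi_w$ to be the smooth dual of $\cV_w\otimes_{R_w}\F$. Let $x_w$ be a generator of $\cV_we_w$, and define $B_w:G_w\to R_w$ by $x_wge_w=B_w(g)x_w$. Put $e=\prod_{w\in\Sigma}e_w$ and $B=\prod_{w\in\Sigma}B_w:G_\Sigma\to R_\Sigma$. By (V1), (V3) and \eqref{classical}, each $e_w\pi_{f,w}$ is a line, and on $\cA_\Sigma$ we have
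\begin{equation}\label{bessel}
ege=B(g)e\quad\text{for }g\in G_\Sigma,\qquad ee_U=e\quad\text{for small }U.
\end{equation}
In particular $e\cA_\Sigma$ is isomorphic to a direct summand of $\cA_\Sigma^U$. For $\s\in W_T$ put
\[
L_\Sigma(\s)=(e\cA_\Sigma(\s))^d,\qquad M_\Sigma(\s)=\bigcup_U(\cA_\Sigma(\s)^U)^d .
\]
Thus $M_\Sigma(\s)$ is the $G_\Sigma$-smooth part of the right module $\cA_\Sigma(\s)^d$, and $M_\Sigma(\s)e=L_\Sigma(\s)$. The module $M_\Sigma^U=(\cA_\Sigma^U)^d$ is completed homology of tame level $U$.

\begin{lemma}\label{ihara}
Let $w\in\Sigma$. If $D$ splits at $w$, no non-zero vector of $H_\Sigma$ is fixed by $SL_2(F_w)$. Moreover, $eX\ne0$ for every non-zero $G_\Sigma$-subrepresentation $X\subset H_\Sigma$.
\end{lemma}

\begin{proof}
By strong approximation, a form fixed by $SL_2(F_w)$ factors through the reduced norm. Such forms vanish after localization at the irreducible representation $\rb$. For the second claim, apply the $e_w$ one after another. If $D$ splits at $w$ and $e_wX=0$, then the unipotent subgroups act trivially on $X$, and so does $SL_2(F_w)$. If $D$ ramifies at $w$, then $X$ is a sum of copies of $\vartheta_w/\varpi$.
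\end{proof}

\begin{proposition}\label{tame}
Let $T\subset P$ and $\s\in W_T$. Assume that $L=L_\Sigma(\s)$ is flat over $R=R_\Sigma(\s)$. Let $\cN\subset\Fun(G_\Sigma,R)$ be the $R$-span of the functions $g\mapsto B(hg)$, $h\in G_\Sigma$. Then
\[
M_\Sigma(\s)\cong\cN\otimes_RL\qquad\text{and}\qquad H_\Sigma(\s)[\m]\cong\pi'_\Sigma\otimes eH_\Sigma(\s)[\m],
\]
where $\pi'_\Sigma$ is the smooth dual of $\cN/\m\cN$. Moreover $\pi'_\Sigma$ embeds into $\bigotimes_{w\in\Sigma}\pi_w$.
\end{proposition}

\begin{proof}
Put $M=M_\Sigma(\s)$. Define $\iota:M\to\Fun(G_\Sigma,L)$ by $\iota(m)(g)=mge$. By \eqref{classical}, the translates of $e\cA_\Sigma(\s)$ span $\cA_\Sigma(\s)[1/p]$. So $\iota$ is injective.

Next, $M$ is spanned by the $Lh$ with $h\in G_\Sigma$. Indeed, $M^U$ is finitely generated over the Iwasawa algebra of $\prod_{P\setminus T}K_v$, so the sum of its submodules $Lhe_U$ is closed. If this sum were proper, Nakayama's lemma would give a non-zero $\phi\in H_\Sigma(\s)^U$ with $eh\phi=0$ for all $h$. This contradicts Lemma \ref{ihara}.

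By \eqref{bessel} we have $\iota(lh)(g)=B(hg)l$ for $l\in L$. Hence $\iota(M)$ is the image of $\cN\otimes_RL\to\Fun(G_\Sigma,L)$. Since $R$ is noetherian, every finitely generated submodule of $\cN$ embeds into some $R^b$ by evaluation at $b$ points. As $L$ is flat, the last map is therefore injective. This proves the first isomorphism, and the second follows by reducing modulo $\m$ and dualizing. Finally, $y\mapsto(g\mapsto yge)$ maps $\bigotimes_w(\cV_w\otimes_{R_w}R)$ onto $\cN$, by (V1).
\end{proof}

\subsection{Multiplicity one}

The next proposition is the level raising argument of Wiles and Diamond, cf. \cite{Dia} and \cite[\S3]{Tay}, written for the projectors $e_w$.

\begin{proposition}\label{free}
Let $\s\in W$. Then $L_\Sigma(\s)$ is free of rank one over $R_\Sigma(\s)$, and $(\varpi,a(\s))$ is a regular sequence in $R_\Sigma$.
\end{proposition}

\begin{proof}
By the global Euler characteristic formula, $R_\Sigma$ is a quotient of $\cO[[x_1,\dots,x_g]]$ by at most $g-2[F:\Q]$ equations. The sequence $a(\s)$ has length $2[F:\Q]$. The first claim implies that $R_\Sigma(\s)$ is finite over $\cO$. So it implies the second claim, and also that $R_\Sigma(\s)$ is a complete intersection.

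A tame type occurs at most once in $\pi_{f,v}$. So each eigensystem occurs at most once in the finite free $\cO$-module $L_\Sigma(\s)$. For $\Sigma=S$, the first claim now follows from Theorem \ref{known}(ii) and Lemma \ref{ihara}, by passing to a direct summand. Assume it for $\Sigma$, and let $\Sigma'=\Sigma\cup\{w\}$ and $q=q_w$. Consider the maps
\[
i=e_w:\cA_\Sigma\to e_w\cA_{\Sigma'},\qquad j=(q^2-1)e_{K_w}:e_w\cA_{\Sigma'}\to\cA_\Sigma[1/p].
\]

\emph{The map $i$ is injective modulo $\varpi$.} Suppose that $\phi\in H_\Sigma$ and $e_w\phi=0$. Conjugating by the diagonal matrices in $K_w$, we see that $\phi$ has zero component for every non-trivial character of $\varpi_w^{-1}\cO_{F_w}/\cO_{F_w}$. So $\phi$ is fixed by $J_w$ and by $K_w$, hence by $SL_2(F_w)$. Thus $\phi=0$.

\emph{The image of $j$ is $\cA_\Sigma$.} Let $J'$ be the group of matrices with diagonal entries in $1+\varpi_w\cO_{F_w}$, upper right entry in $\varpi_w^{-1}\cO_{F_w}$, and lower left entry in $\varpi_w^2\cO_{F_w}$. It is conjugate to the pro-unipotent radical of the Iwahori subgroup, and $\theta$ extends to it. Since $\rb_w$ is unramified, every $\pi_{f,w}$ has depth zero, and so contains a $(J',\theta)$-eigenvector. Hence $e_w\cA_{\Sigma'}$ is the $(J',\theta)$-eigenspace.

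Fix a compact open subgroup away from $w$. Integration over $D^\times\backslash\bG$ modulo the center, divided by the volume of the level subgroup, pairs the forms with central characters $\psi$ and $\psi^{-1}$ perfectly. Modulo the center, the volume of $K_w$ is $q^2-1$ times that of $J'$. So $j$ is the transpose of the map $i$ formed with $\psi^{-1}$, $\theta^{-1}$ and $\rb\otimes\bar\psi^{-1}$. That map is integral and injective modulo $\varpi$, so $j$ is integral and surjective.

For $b$ of valuation $-1$, the matrix $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ moves the standard vertex of the tree by distance two. So $e_{K_w}n(b)$ acts on $\cA_\Sigma[1/p]$ as $(T_w^2S_w^{-1}-q-1)/(q^2+q)$. It follows that
\[
ji=\xi:=q^{-2}(q-1)\big((q+1)^2-T_w^2S_w^{-1}\big).
\]
The two properties of $i$ and $j$ persist after taking $\s$-parts, by projectivity, and after applying the projectors at $\Sigma$. Put $N=L_\Sigma(\s)$ and $N'=L_{\Sigma'}(\s)$. Dualizing, we get an injection $N\to N'$ with torsion-free cokernel and a surjection $N'\to N$, whose composite is $\xi$.

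Enlarging $E$, choose an $\cO$-valued eigensystem $f$ occurring in $N$. Let $\fp\subset R_\Sigma(\s)$ and $\fp'\subset R_{\Sigma'}(\s)$ be its kernels. Let $\Omega(N)$ be the cokernel of the map from $N[\fp]$ to the torsion-free quotient of $N/\fp N$, and define $\Omega(N')$ likewise. Sources and targets have rank one. Since $\pi_{f,w}$ is infinite-dimensional, $\xi(f)\ne0$. Therefore
\[
\operatorname{length}\Omega(N')=\operatorname{length}\Omega(N)+\operatorname{length}\cO/\xi(f).
\]
The duals of $\fp/\fp^2$ and $\fp'/\fp'^2$ are Selmer groups of $\ad^0\rho_f\otimes E/\cO$ whose local conditions differ only at $w$. So their lengths differ by at most the length of $(\ad^0\rho_f(-1)\otimes E/\cO)^{\Frob_w}$. If $\alpha,\beta$ are the eigenvalues of $\rho_f(\Frob_w)$, this length is the valuation of
\[
(q-1)(q-\alpha/\beta)(q-\beta/\alpha)=q^2\xi(f).
\]

Now apply Diamond's criterion \cite[Thm. 2.4]{Dia}. For a module $N$ as here, in which each eigensystem occurs at most once, it says that $\operatorname{length}\Omega(N)\ge\operatorname{length}\fp/\fp^2$ if and only if the ring is a complete intersection and $N$ is free over it. The inequality thus holds for $N$. So it holds for $N'$, and $N'$ is free.
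\end{proof}

\subsection{Places above \texorpdfstring{$p$}{p}}

\begin{proposition}\label{atp}
There are representations $\pi_v$ of type $1$, for $v\in P$, such that for every $\Sigma$ the module $L_\Sigma$ is flat over $R_\Sigma$ and $eH_\Sigma[\m]\cong\bigotimes_{v\in P}\pi_v$.
\end{proposition}

\begin{proof}
The element $\varpi$ is regular on $L_\Sigma$ and on $R_\Sigma$. So for flatness it suffices to treat $(eH_\Sigma)^\vee$ over $\bar R_\Sigma=R_\Sigma/\varpi$.

First let $\Sigma=S$. We apply Theorem \ref{factor} to $eH_S$, $\bar R_S$ and the groups $G_v/Z_v^1$. Conditions (C1) and (C2) follow from \ref{sec:setup} and Proposition \ref{free}. For (C3), let $\s\in W_{P\setminus\{v\}}$, and put $\tau=eH_S(\s)[\m]$. The module $L_S(\s)$ is a direct summand of the flat module in Theorem \ref{known}(iii), so it is flat. By Proposition \ref{tame}, the representation $H_S(\s)^U[\m]$ of type $r$ is a sum of copies of $\tau$. Since $\tau$ has multiplicity-free socle, there are $r$ copies.

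Admissible representations satisfy the Krull--Schmidt theorem. Indeed, the finite socle bounds the number of summands, and Fitting's lemma on each space of invariants shows that indecomposables have local endomorphism rings. We may therefore cancel $r$ in conditions (1)--(4), and $\tau$ is of type $1$. Now Theorem \ref{known}(iv) gives (C3). This settles the case $\Sigma=S$.

For general $\Sigma$, the maps $i$ above give an embedding $eH_S\to eH_\Sigma$. We claim that it induces
\begin{equation}\label{basechange}
\Ext^j_{\bar R_\Sigma}(\bar R_S,eH_\Sigma(V))=\begin{cases}eH_S(V)&j=0,\\0&j>0,\end{cases}
\end{equation}
for every finite-dimensional smooth representation $V$ of $\prod_PK_v/Z_v^1$. By d\'evissage we may take $V=\s\in W$. Then $eH_\Sigma(\s)^\vee\cong\bar R_\Sigma/(a(\s))$, and $a(\s)$ is regular in both $\bar R_\Sigma$ and $\bar R_S$. The Koszul complex gives the vanishing for $j>0$. For $j=0$ we have an inclusion of two spaces of the same dimension as $\bar R_S/(a(\s))$. This proves \eqref{basechange}.

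Passing to the limit over $V$ and changing rings, we obtain
\[
\Ext^j_{\bar R_\Sigma}(\F,eH_\Sigma)\cong\Ext^j_{\bar R_S}(\F,eH_S)\qquad\text{for all }j.
\]
The cases $j=1$ and $j=0$ are the two assertions.
\end{proof}

\subsection{The main result}

By Propositions \ref{tame} and \ref{atp},
\begin{equation}\label{split}
H_\Sigma[\m]\cong\pi'_\Sigma\otimes\bigotimes_{v\in P}\pi_v,\qquad\pi'_\Sigma\subset\bigotimes_{w\in\Sigma}\pi_w .
\end{equation}
We have $\pi'_\Sigma\cong H_\Sigma[\m](\s)$ for $\s\in W$, so $\pi'_\Sigma$ does not depend on the bases used to define the maps $R_w\to R_\Sigma$. To show that the inclusion is an equality, we realize local deformations globally. Put $R_\loc=\widehat\bigotimes_{w\in\Sigma}R_w$.

\begin{lemma}\label{lift}
Let $A$ be an artinian quotient of $R_\loc$. There are a finite set $Q$ of places outside $\Sigma\cup P$ and a homomorphism $R_{\Sigma\cup Q}\to A$ with the following properties. For $w\in Q$, we have $q_w\equiv1\bmod p$ and $\rb(\Frob_w)$ has distinct eigenvalues. For suitable bases, $R_\loc\to R_{\Sigma\cup Q}\to A$ is the quotient map.
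\end{lemma}

\begin{proof}
Choose $n\ge1$ such that $p^n$ kills the group $1+\m_A$. By (G1) there is a set $Q$ of Taylor--Wiles places with $q_w\equiv1\bmod p^n$ such that $H^1(\cG_{F,\Sigma\cup P},\ad^0\rb(1))$ injects into $\bigoplus_{w\in Q}H^1(F_w,\ad^0\rb(1))$, cf. \cite[\S2]{Tay}. Let $\Gamma=\cG_{F,\Sigma\cup P\cup Q}$. A class in $H^1(\Gamma,\ad^0\rb(1))$ which is trivial at $Q$ is unramified at $Q$, and so it is zero. By Poitou--Tate duality, $H^2(\Gamma,\ad^0\rb)$ injects into the sum of the local groups $H^2$, and $H^1(\Gamma,\ad^0\rb)$ surjects onto $\bigoplus_{w\in\Sigma}H^1(F_w,\ad^0\rb)$.

We lift $\rb$ along a chain of small extensions from $\F$ to $A$, keeping the determinant $\psi\varepsilon$. At each stage we require that the restriction at every split $w\in\Sigma$ be equivalent to the tautological lifting. The local obstructions to the next stage vanish:
\begin{itemize}
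\item at split $w\in\Sigma$, because the tautological lifting extends to $A$;
\item at $P$ and where $D$ ramifies, because $H^2$ vanishes;
\item at $w\in Q$, because the lifting is a sum of two tame characters, and these lift by the choice of $n$.
\end{itemize}
So a global lift exists. We correct it by a class in $H^1(\Gamma,\ad^0\rb)$ to restore the requirement at $\Sigma$.
\end{proof}

\begin{proposition}\label{away}
We have $\pi'_\Sigma=\bigotimes_{w\in\Sigma}\pi_w$.
\end{proposition}

\begin{proof}
Fix a level $U$, and put $N=\widehat\bigotimes_{w\in\Sigma}\cV_w^{U_w}$. This is a finite module over $(R_\loc,\m_\loc)$. It suffices to prove that $\dim(\pi'_\Sigma)^U\ge\dim N/\m_\loc N$.

By (V2), finitely many of the maps $y\mapsto yge_w$ embed $\cV_w^{U_w}$ into a finite free $R_w$-module. All these modules are topologically free over $\cO$. So the tensor product of these maps is an embedding $N\subset R_\loc^b$, given by $b$ points of $G_\Sigma$. By the Artin--Rees lemma, $N\cap\m_\loc^nR_\loc^b\subset\m_\loc N$ for some $n$. Apply Lemma \ref{lift} to $A=R_\loc/\m_\loc^n$, and put $e_Q=\prod_{w\in Q}e_w$.

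Let $\cN$ be the module of Proposition \ref{tame} for $\Sigma\cup Q$ and $T=\emptyset$. Then $(\cN e_Q)^U$ is a quotient of $N\otimes_{R_\loc}R_{\Sigma\cup Q}$. Evaluation at the $b$ points, followed by $R_{\Sigma\cup Q}\to A$, maps it onto the image of $N$ in $A^b$. That image surjects onto $N/\m_\loc N$. For $X=(\pi'_{\Sigma\cup Q})^U$ we conclude that
\[
\dim e_QX\ge\dim N/\m_\loc N .
\]

Since $X^{\prod_QK_w}\cong(\pi'_\Sigma)^U$, it remains to compare $e_QX$ with these invariants. Let $w\in Q$. Every $\pi_{f,w}$ is a principal series whose reduction is one fixed irreducible unramified principal series $I_w$. By the Brauer--Nesbitt principle \cite{Vig2}, $I_w$ is the only irreducible $G_w$-subquotient of $X$. As $\dim e_wI_w=\dim e_w\pi_w=1$, the image of any $G_w$-map $X\to\pi_w$ is zero or isomorphic to $I_w$. By \eqref{split} these maps separate the points of $X$, and each vector lies in a finite sum of copies of $\pi_w$. So $X$ is a direct sum of copies of $I_w$ under $G_w$. Hence it is a direct sum of copies of $\bigotimes_QI_w$. Since $\dim I_w^{K_w}=1$, the two spaces have the same dimension.
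\end{proof}

\begin{lemma}\label{modified}
If $w\notin P$ and $D$ splits at $w$, then $\pi_w$ is the representation $\bar\pi(\rb_w)$ given by the modified mod $p$ local Langlands correspondence.
\end{lemma}

\begin{proof}
Both representations are essentially AIG in the sense of \cite[\S3.2]{EH}, with the same socle. Let $\tilde\pi$ be the essentially AIG envelope of this socle. The minimality which defines $\bar\pi(\rb_w)$ \cite[\S5.1]{EH} and the description of the specializations of $\cV_w$ \cite[\S6.2]{EH} give $\bar\pi(\rb_w)\subset\pi_w\subset\tilde\pi$. By \cite[\S5.2]{EH} and \cite{Hel1}, we have $\bar\pi(\rb_w)=\tilde\pi$ unless $\rb_w$ is non-semisimple and $\rb_w^{\rm ss}$ is a twist of $1\oplus\omega$. Assume that we are in this case. By \eqref{split} and Proposition \ref{away}, $\pi_w$ embeds into $H_\Sigma[\m]$ for $\Sigma\ni w$.

If $w\in S$, then $q_w\not\equiv\pm1\bmod p$ by (G2), and every lift of $\rb_w$ is special. All irreducible $G_w$-subquotients of $H_\Sigma$ are then twists of the Steinberg representation. As $\dim e_w\pi_w=1$, the representation $\pi_w$ is irreducible, and we are done.

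If $w\notin S$, then $q_w\equiv1\bmod p$ and $\rb(\Frob_w)$ is not semisimple. By \cite[\S4]{Hel1}, $\bar\pi(\rb_w)$ has length two, while $\tilde\pi$ has length three and a ramified Jacquet module. It is therefore enough to show that the Jacquet module of $\pi_w$ is unramified.

By class field theory, the normalized action of the diagonal torus on the Jacquet module of $\cA_\Sigma$ gives two operator-valued characters $\chi,\chi'$ of the Weil group. Label them so that, for special $\pi_{f,w}$, the character $\chi'$ is the one on the quotient of $\rho_f$. Let $\rho$ be the universal deformation and $s$ an element of inertia. Then
\[
(\rho(s)-\chi(s))\,(\rho(\Frob_w)-\chi'(\Frob_w))=0,
\]
because this holds for each $\pi_{f,w}$ and the Jacquet module is torsion-free. On the Jacquet module of $\pi_w$ we may replace $\rho$ by $\rb$. A non-zero off-diagonal entry of $\rb(\Frob_w)$ then shows that $\chi(s)=1$. Since $\chi\chi'$ is unramified, $\chi'(s)=1$ too.
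\end{proof}

\begin{theorem}\label{main}
Let $\rb$ be modular and generic. Then $\pi_{\rb}\cong\bigotimes'_w(\pi_w\otimes\Fb)$, where the product is restricted with respect to the lines $\pi_w^{K_w}$ for $w\notin S\cup P$. The factors have the properties {\rm(i)--(iii)} of Theorem \ref{mainintro}.
\end{theorem}

\begin{proof}
Extend scalars to $\Fb$. For each $\Sigma$, \eqref{split} and Proposition \ref{away} give an isomorphism
\[
\varphi_\Sigma:H_\Sigma[\m]\longrightarrow\bigotimes_{w\in\Sigma\cup P}\pi_w .
\]
Let $w\notin\Sigma\cup P$, and take $K_w$-invariants in $\varphi_{\Sigma\cup\{w\}}$. By admissibility we find $\dim\pi_w^{K_w}=1$. Fix a basis of this line. The restriction of $\varphi_{\Sigma\cup\{w\}}$ then differs from $\varphi_\Sigma$ by an automorphism $\gamma$ of the target. Composing $\varphi_{\Sigma\cup\{w\}}$ with $\gamma^{-1}\otimes1$ makes the two compatible. Enumerating the places and passing to the union gives the isomorphism. Properties (i)--(iii) follow from Proposition \ref{atp}, Lemma \ref{modified} and Lemma \ref{ramified}.
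\end{proof}

\section{Connection with \texorpdfstring{$p$}{p}-adic Banach space representations}

\subsection{Completed cohomology}

Let $U\subset G_\Sigma$ be a level. The $\varpi$-adic completion $\widehat{\cA}_\Sigma^U$ of $\cA_\Sigma^U$ is completed cohomology, and $M_\Sigma^U$ is its Schikhof dual. Let $E'/E$ be a finite extension with residue field $\F'$, and let $x:R_\Sigma\to\cO_{E'}$ be a homomorphism of $\cO$-algebras. We denote by $\Pi(x)^U$ the subspace of $\widehat{\cA}_\Sigma^U\otimes_\cO E'$ on which $R_\Sigma$ acts through $x$. It is an admissible unitary Banach space representation of $\prod_{v\in P}G_v$. The point $x$ need not be classical.

\begin{theorem}\label{banach}
Let $\rb$ be modular and generic, and assume that $\rb_v$ is indecomposable for all $v\in P$. After enlarging $E$, the following holds.
\begin{enumerate}
\item[(i)] There are topologically free compact $R_\Sigma$-modules $L_v$ with an action of $G_v$ and $L_v/\m L_v\cong\pi_v^\vee$, and an admissible $R_\Sigma[G_\Sigma]$-module $\cN$, such that for every level $U$
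\[
M_\Sigma^U\cong\cN^U\otimes\widehat{\bigotimes_{v\in P}}L_v ,
\]
all tensor products being taken over $R_\Sigma$.
\item[(ii)] For every $x$, the space $\Pi_v(x)=\Hom^{\rm cont}_{R_\Sigma}(L_v,E')$ is a non-zero admissible unitary Banach space representation of $G_v$, whose unit ball reduces to $\pi_v\otimes\F'$. It is absolutely irreducible if $\rb_v$ is irreducible.
\item[(iii)] The representation $\Pi(x)^U$ is a direct sum of finitely many copies of $\widehat\bigotimes_{v\in P}\Pi_v(x)$. It is non-zero if $U$ is small enough.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) We saw in the proof of Theorem \ref{factor} that $\End_{G_v}(\pi_v)\cong\F^m$ for some $m$. By Theorem \ref{known}(iv), $m=1$. The $\pi_v$ are finitely generated, so their tensor products also have endomorphism ring $\F$. By Proposition \ref{atp}, $L_\Sigma$ is topologically free, and the modules
\[
X_n=\Hom^{\rm cont}_{R_\Sigma}(L_\Sigma,R_\Sigma/\m^n)
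\]
form a deformation of $\bigotimes_v\pi_v$. Applying Proposition \ref{deform} repeatedly, we get $X_n\cong\bigotimes_vX_{v,n}$ for deformations $(X_{v,n})$ of $\pi_v$. Put $L_v=\varprojlim_n\Hom_{R_\Sigma}(X_{v,n},R_\Sigma/\m^n)$. Then $L_\Sigma\cong\widehat\bigotimes_vL_v$, and Proposition \ref{tame} gives (i).

(ii) The module $L_v\otimes_{R_\Sigma,x}\cO_{E'}$ is topologically free over $\cO_{E'}$, with reduction $(\pi_v\otimes\F')^\vee$. Schikhof duality gives the first claim. If $\rb_v$ is irreducible, the reduction of $\Pi_v(x)$ is absolutely irreducible by Theorem \ref{known}(iv). Hence so is $\Pi_v(x)$.

(iii) By (i),
\[
\Pi(x)^U=\Hom^{\rm cont}_{R_\Sigma}(M_\Sigma^U,E')\cong\Hom_{R_\Sigma}(\cN^U,E')\otimes\widehat{\bigotimes_{v\in P}}\Pi_v(x).
\]
The first factor is finite-dimensional. For small $U$ we have $B\in\cN^U$ and $B(1)=1$. So evaluation at $1$ maps $\cN^U$ onto $R_\Sigma$, and the first factor is non-zero.
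\end{proof}

\end{document}
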